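\documentclass{amsart}
\usepackage{amsfonts}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{example}[theorem]{Example}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\Vol}{\mathrm{Vol}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cN}{\mathcal{N}}

\begin{document}
\title[A sharp Alon--Boppana--Serre theorem for scalar curvature]{A sharp
Alon--Boppana--Serre theorem for three-dimensional manifolds with scalar
curvature lower bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By Cheng's comparison theorem, a closed manifold with Ricci curvature bounded
below has at least a fixed multiple of its volume in eigenvalues under any
level exceeding the bottom spectrum of the model hyperbolic space. We prove
that in dimension three this holds, with the same sharp level, under a lower
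bound on the scalar curvature alone. The only correction is the number of
$\mathbb{S}^2\times\mathbb{S}^1$ summands, and it cannot be omitted. Upper
bounds for all eigenvalues and a lower bound for the spectral density of
universal covers follow.
\end{abstract}

\maketitle

\section{Introduction}

The Laplacian of a closed connected Riemannian manifold $M$ has eigenvalues
$0=\lambda_0<\lambda_1\leq\lambda_2\leq\cdots$. We write $\cN(\lambda)$ for the
number of indices $j\geq0$ with $\lambda_j\leq\lambda$. When $M$ is noncompact,
$\lambda_0(M)$ denotes the bottom of its spectrum.

Suppose that $M^n$ is complete with $\Ric\geq-(n-1)K$ and $K>0$. Cheng \cite{C}
compared the Dirichlet eigenvalues of geodesic balls in $M$ with those in
hyperbolic space. For noncompact $M$ this gives $\lambda_0(M)\leq(n-1)^2K/4$.
For closed $M$, a packing by disjoint balls (see also \cite{Bu}) gives
\begin{equation}
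\cN\Big((1+\varepsilon)\frac{(n-1)^2}{4}K\Big)\geq
c(n,\varepsilon)\,K^{n/2}\,\Vol(M)  \label{cheng}
\end{equation}
for every $\varepsilon>0$. Thus no large closed manifold has a spectral gap
substantially better than that of the model. For hyperbolic surfaces this
phenomenon was found by Huber \cite{Hu}. For regular graphs it is the
Alon--Boppana bound \cite{Ni}, and the statement about a positive proportion of
eigenvalues is due to Serre \cite{Se}. Without geometric assumptions there is no
upper bound for $\lambda_1$ in terms of the volume when $n\geq3$ \cite{CD}. The
bounds of Korevaar \cite{K} and Hassannezhad \cite{Ha} use the Ricci curvature
of a conformal metric.

Munteanu and Wang \cite{MW,MW1} showed that in dimension three the noncompact
half of Cheng's theorem is a statement about the scalar curvature $S$: under
suitable topological assumptions, $S\geq-6K$ implies $\lambda_0(M)\leq K$. An
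auxiliary Ricci lower bound in \cite{MW1} was removed in \cite{MW2} for
manifolds with finitely many ends and finite first Betti number. For spin
manifolds, sharp bounds and rigidity theorems have been obtained from index
theory by Davaux \cite{Da}, Wang and Zhu \cite{WZ1,WZ2}, Liu \cite{Liu}, and Bei
and Cecchini \cite{BC}. All these results concern the bottom of the spectrum. On
a closed manifold that number is zero, and the corresponding question is whether
(\ref{cheng}) survives. We show that it does.

For a closed three-manifold $M$, let $b(M)$ be the largest number of disjoint
embedded two-sided spheres and projective planes whose union has connected
complement. If $M$ is orientable, this is the number of
$\mathbb{S}^2\times\mathbb{S}^1$ summands in its prime decomposition. In general
$b(M)\leq b_1(M)$, and $b(M)=0$ if $M$ is aspherical. We write
$s_-=\max\{-s,0\}$.

\begin{theorem}\label{A1}
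There is a universal constant $C_0$ such that the following holds with
$c(\varepsilon)=\exp(-C_0/\varepsilon^2)$. For every closed connected
three-dimensional Riemannian manifold $(M,g)$, every $K>0$ and every
$0<\varepsilon\leq1$,
\begin{equation*}
\cN\big((1+\varepsilon)K\big)+b(M)+\int_M(S+6K)_-^{3/2}
>c(\varepsilon)\,K^{3/2}\,\Vol(M).
\end{equation*}
In particular, if $S\geq-6K$, then
\begin{equation*}
\cN\big((1+\varepsilon)K\big)>c(\varepsilon)\,K^{3/2}\,\Vol(M)-b(M).
\end{equation*}
\end{theorem}

Nothing is assumed about the Ricci curvature, the diameter or the injectivity
radius. In terms of individual eigenvalues the theorem reads as follows.

\begin{corollary}\label{A2}
Let $(M,g)$ be a closed connected three-dimensional manifold with $S\geq-6K$ for
some $K\geq0$. Then for all $k\geq1$ and $0<\varepsilon\leq1$,
\begin{equation*}
\lambda_k(M)\leq(1+\varepsilon)K+
2\left(\frac{k+b(M)}{c(\varepsilon)\,\Vol(M)}\right)^{2/3}.
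\end{equation*}
Consequently, for any sequence of such manifolds $M_i$ with the same $K$ and any
indices $k_i\geq1$ with $k_i+b(M_i)=o(\Vol(M_i))$, we have
$\limsup_{i\to\infty}\lambda_{k_i}(M_i)\leq K$.
\end{corollary}

Read in the other direction, an orientable manifold of large volume with
$S\geq-6$ and $\lambda_1>1+\varepsilon$ must have a number of
$\mathbb{S}^2\times\mathbb{S}^1$ summands at least proportional to its volume.

The level $K$, the term $b(M)$ and the restriction to dimension three can all be
tested on towers of coverings. By a tower over $X$ we mean a sequence of finite
normal coverings $X_i\to X$, of degrees $d_i$, whose groups decrease to the
trivial group. Let $\widetilde{\cN}(\lambda)$ be the spectral density of the
universal cover $\widetilde X$, that is, the integral over a fundamental domain
of the diagonal of the kernel of the spectral projection for $[0,\lambda]$. Along
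a tower,
\begin{equation}
d_i^{-1}\,\cN_{X_i}(\lambda)\to\widetilde{\cN}(\lambda)  \label{tower}
\end{equation}
at every continuity point of $\widetilde{\cN}$, see \cite{Do}.

\begin{example}\label{E1}
For a tower $M_i$ over a closed hyperbolic three-manifold we have $S=-6$ and
$b(M_i)=0$. By (\ref{tower}) and the Plancherel formula of $\mathbb{H}^3$, the
ratio $\cN_{M_i}(\lambda)/\Vol(M_i)$ tends to $0$ for $\lambda\leq1$, and to
$(\lambda-1)^{3/2}/(6\pi^2)$ for $\lambda>1$. So the level $K$ in Theorem
\ref{A1} is sharp, and $c(\varepsilon)$ must tend to zero with $\varepsilon$.
\end{example}

We do not claim that the rate at which our $c(\varepsilon)$ tends to zero is
optimal.

\begin{example}\label{E2}
As in \cite[Example 1.2]{MW1}, which is credited there to Chodosh, give
$X=(\mathbb{S}^2\times\mathbb{S}^1)\#(\mathbb{S}^2\times\mathbb{S}^1)$ a metric
with $S>0$ \cite{GL}. Then $\lambda_0(\widetilde X)>0$ by \cite{B}. Along a tower
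over $X$ we have $\cN_{X_i}(\lambda)=o(d_i)$ for
$\lambda<\lambda_0(\widetilde X)$, while $b(X_i)=d_i+1$. So $b(M)$ cannot be
replaced by a sublinear function of $b(M)$. In the same way, a tower over the
product of a closed hyperbolic $(n-2)$-manifold with a small round
$\mathbb{S}^2$ shows that (\ref{cheng}) fails under a scalar curvature bound when
$n\geq4$.
\end{example}

Passing to the limit along towers, we also obtain a statement about universal
covers. Here $b_1^{(2)}(M)$ is the first $L^2$-Betti number.

\begin{theorem}\label{A3}
Let $(M,g)$ be a closed connected three-dimensional manifold with $S\geq-6K$ for
some $K\geq0$. Then for $0<\varepsilon\leq1$,
\begin{equation*}
\widetilde{\cN}\big((1+\varepsilon)K\big)\geq
c(\varepsilon)\,K^{3/2}\,\Vol(M)-b_1^{(2)}(M)
\end{equation*}
and
\begin{equation*}
\lambda_0(\widetilde M)\leq(1+\varepsilon)K+
2\left(\frac{b_1^{(2)}(M)}{c(\varepsilon)\,\Vol(M)}\right)^{2/3}.
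\end{equation*}
If $M$ is aspherical, the terms containing $b_1^{(2)}(M)$ may be omitted.
\end{theorem}

For aspherical $M$ the second inequality returns the known bound
$\lambda_0(\widetilde M)\leq K$ of \cite{MW1,WZ1}, and the first one says how
much spectrum lies below $(1+\varepsilon)K$. Both inequalities also apply to the
cover in Example \ref{E2}, for which the conclusion of \cite{MW1} is false.

Let us describe the proof of Theorem \ref{A1}, with $K=1$. Cheng's argument is
not available, since $S\geq-6$ does not give the hyperbolic bound for the volume
growth of balls \cite{KSX}. Instead we work with Green's functions of an operator
$-\Delta+q$. Given $N$ poles, we divide them into two groups, form the
corresponding sums $f$ and $h$ of Green's functions, and consider the quotient
$u=f/h$. It is harmonic for the conformal metric $h^4g$, a metric with many ends
of the kind introduced by Brill and Lindquist \cite{BL}. Hence at most $N+b(M)$
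components of a regular level set of $u$ have positive Euler characteristic. We
then apply the level set method, which goes back to Schoen and Yau \cite{SY} and
Jezierski and Kijowski \cite{JK}, in the form given by Stern \cite{S}. The
resulting cubic gradient estimate is modelled on \cite[Claim 1]{MW1}. Its terms
are conformally invariant, so the sharp constant is not affected by the factor
$h$. It shows that a function $v$ behaving like $u^{\beta}$ for small $u$, with
$\beta$ slightly larger than $1/2$, has Rayleigh quotient at most
$1+\varepsilon/2$, up to an error depending on $N$, $b(M)$ and $q$.

The main difficulty is to make $v$ large compared with this error and almost
orthogonal to the low eigenfunctions. We choose the poles at random and assign
each of them to $f$ with a small probability $t$. The squared norm of $v$ should
then be of order $t$, while the squared norm of its expectation is of order
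$t^{2\beta}$. This is where the threshold $\beta=1/2$ comes from. On a manifold
with collapsed regions or thin necks, however, there is no a priori lower bound
for the norm of $v$. To obtain one, we choose the potential $q$ and the weights of
the poles by a fixed point argument, which resembles Sinkhorn's scaling of a
positive matrix \cite{Si}. The symmetry of the Green's function then turns the
absence of low eigenvalues into the required bound.

Section \ref{Quot} contains the level set estimate, and Section \ref{Pot} the
construction of the potential. Theorem \ref{A1} and Corollary \ref{A2} are proved
in Section \ref{Est}, and Theorem \ref{A3} in Section \ref{Cov}.

\section{Quotients of Green's functions\label{Quot}}

From now on $(M,g)$ is closed, connected and three-dimensional, $d$ is its
distance function, and $b=b(M)$. Integrals are over $M$ and with respect to the
volume measure $dV$ unless indicated otherwise. The letters $C$ and $c$ denote
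positive universal constants, and $C_\varepsilon$ denotes a constant bounded by
$\exp(C/\varepsilon)$.

For a continuous function $q>0$, let $G=G_q$ be the Green's function of
$-\Delta+q$. We use the following standard facts. It is positive, symmetric and
decreasing in $q$, and $\int q\,G(x,\cdot)=1$. Moreover,
\begin{equation}
A^{-1}d^{-1}\leq G\leq A\,d^{-1},\qquad|\nabla G|\leq A\,d^{-2},  \label{green}
\end{equation}
where $A$ depends only on $(M,g)$ and on positive upper and lower bounds for $q$.
If $q$ is Lipschitz, then $G(x,\cdot)$ is $C^2$ away from $x$ and
$|\nabla^2G|\leq A'd^{-3}$. Finally, $G$ and $\nabla G$ depend continuously on
$q\in C(M)$, locally uniformly off the diagonal. A \emph{Green sum} is a function
$\sum_ic_i\,G(x_i,\cdot)$ with finitely many poles $x_i$, at least one, and with
coefficients $c_i>0$.

\begin{lemma}\label{log}
Every Green sum $f$ satisfies $\int|\nabla\log f|^2=\int q$. If $f_1,\dots,f_N$
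are Green sums and $p_j=f_j/\sum_lf_l$, then
\begin{equation*}
\sum_j\int|\nabla p_j|^2\leq\int q.
\end{equation*}
\end{lemma}

\begin{proof}
Integrate $\Delta\log f=q-|\nabla\log f|^2$ outside balls of radius $r$ about the
poles. The boundary terms are $O(r)$ by (\ref{green}), and the first statement
follows.

For a set $I$ of indices put $p_I=\sum_{j\in I}p_j$. Unless it is constant, $p_I$
has the form $f/(f+h)$ with Green sums $f$ and $h$. Hence
$|\nabla p_I|\leq\frac14|\nabla\log f-\nabla\log h|$ and
$\int|\nabla p_I|^2\leq\frac14\int q$. Since $\sum_j\nabla p_j=0$, the average of
$|\nabla p_I|^2$ over all subsets $I$ equals $\frac14\sum_j|\nabla p_j|^2$.
\end{proof}

In the rest of this section $q$ is of class $C^2$, and $f$ and $h$ are Green sums
with disjoint sets of poles. Let $\Pi$ be the set of all their poles and $N$ its
cardinality. Put
\begin{equation*}
u=f/h,\qquad w=\log u.
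\end{equation*}
On $M\setminus\Pi$ the functions $f$ and $h$ are $C^3$, and
$\mathrm{div}(h^2\nabla u)=h\Delta f-f\Delta h=0$. So $u$ is harmonic for the
metric $\tilde g=h^4g$, whose scalar curvature is
\begin{equation}
\tilde S=h^{-4}(S-8q).  \label{conf}
\end{equation}
As $u$ tends to $\infty$ at the poles of $f$ and to $0$ at the poles of $h$, it is
a proper map from $M\setminus\Pi$ to $(0,\infty)$. By Sard's theorem almost every
value is regular.

\begin{lemma}\label{euler}
Every regular level set $\Sigma$ of $u$ satisfies $\chi(\Sigma)\leq2(N+b)$.
\end{lemma}

\begin{proof}
By the maximum principle, each component of $M\setminus\Sigma$ contains a pole.
Let $\Sigma'$ be the union of the components of $\Sigma$ that are spheres or
projective planes, and let $n$ be their number. They are two-sided, and
$M\setminus\Sigma'$ has at most $N$ components. Consider the connected graph
whose vertices are the components of $M\setminus\Sigma'$ and whose edges are the
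components of $\Sigma'$. At least $n-N+1$ edges lie outside a spanning tree, and
the union of the corresponding surfaces has connected complement. Thus
$n-N+1\leq b$, and $\chi(\Sigma)\leq2n\leq2(N+b)$.
\end{proof}

\begin{lemma}\label{cubic}
Let $\eta>0$ be a smooth function on $\mathbb{R}$ such that $\eta'/\eta$,
$\eta''/\eta$ and $e^{|s|/2}\eta(s)$ are bounded. Then, with $\eta$ and its
derivatives evaluated at $w$,
\begin{equation}
\int\big(\eta^2+\eta\eta''-2\eta'^2\big)|\nabla w|^3\leq
\frac12\int(8q-S)\,\eta^2\,|\nabla w|+4\pi(N+b)\int_{\mathbb{R}}\eta^2(s)\,ds.
\label{cub}
\end{equation}
\end{lemma}

\begin{proof}
At distance $r$ from a pole we have $|\nabla w|=O(1/r)$ and $\eta^2(w)=O(r)$. So
$\eta^2(w)|\nabla w|^3$ is integrable. By dominated convergence, it suffices to
prove (\ref{cub}) for smooth $\eta\geq0$ with compact support.

Until the last step, all quantities refer to $\tilde g$. Put $y=|\nabla u|$ and
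$\zeta(u)=\eta^2(\log u)/u$. On $\{y>0\}$ define
\begin{equation*}
F=|\nabla^2u|^2-|\nabla y|^2+\Ric(\nabla u,\nabla u).
\end{equation*}
For $y_\delta=(y^2+\delta)^{1/2}$, the Bochner formula gives
$\Delta y_\delta\geq F/y_\delta$ on $\{y>0\}$ and $\Delta y_\delta\geq0$ on
$\{y=0\}$. On the support of $\zeta(u)$, the function $F/y_\delta$ is bounded
below uniformly in $\delta$. Since $\Delta\zeta(u)=\zeta''y^2$, integration by
parts and Fatou's lemma yield
\begin{equation*}
\int\zeta''y^3\geq\int_{\{y>0\}}\zeta\,F/y.
\end{equation*}
On a regular level set $\Sigma$, with scalar curvature $S_\Sigma$, the Gauss
equation gives (see \cite{S} or \cite[(1.1)]{MW1})
\begin{equation*}
F=\tfrac12|\nabla^2u|^2+\tfrac12(\tilde S-S_\Sigma)\,y^2.
\end{equation*}
We use the Kato inequality $|\nabla^2u|^2\geq\frac32|\nabla y|^2$, the co-area
formula, the Gauss--Bonnet theorem and Lemma \ref{euler} to get
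\begin{equation}
\int\zeta''y^3\geq\frac34\int_{\{y>0\}}\zeta\,\frac{|\nabla y|^2}{y}
+\frac12\int\tilde S\,\zeta\,y-4\pi(N+b)\int_0^\infty\zeta(s)\,ds.  \label{stern}
\end{equation}
Let $\beta(u)=2\eta(\eta-\eta')/u^2$. Expanding the square of
$\eta\nabla y-2(\eta-\eta')\,y\,\nabla u/u$ shows that
\begin{equation*}
\zeta\,\frac{|\nabla y|^2}{y}\geq2\beta\,\langle\nabla y,\nabla u\rangle
-4(\eta-\eta')^2\,\frac{y^3}{u^3}.
\end{equation*}
Also $\int\beta\langle\nabla y,\nabla u\rangle=-\int\beta'y^3$, because $u$ is
harmonic and $y$ is locally Lipschitz. A direct computation gives
\begin{align*}
u^3\zeta''&=2\eta^2-6\eta\eta'+2\eta'^2+2\eta\eta'',\\
u^3\beta'&=-4\eta^2+8\eta\eta'-2\eta'^2-2\eta\eta'',
\end{align*}
so that
$-u^3\zeta''-\frac32u^3\beta'-3(\eta-\eta')^2=\eta^2+\eta\eta''-2\eta'^2$.
Therefore (\ref{stern}) becomes
\begin{equation*}
\int\big(\eta^2+\eta\eta''-2\eta'^2\big)|\nabla w|^3\leq
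-\frac12\int\tilde S\,\eta^2|\nabla w|+4\pi(N+b)\int_{\mathbb{R}}\eta^2(s)\,ds.
\end{equation*}
Now return to $g$. The left side is conformally invariant, and by (\ref{conf})
the first term on the right is $\frac12\int(8q-S)\eta^2|\nabla w|$.
\end{proof}

For $0<\varepsilon\leq1$ we fix, once and for all,
\begin{equation*}
\alpha=\frac{\varepsilon}{40},\qquad
\eta(s)=\big(\cosh\alpha s\big)^{-\frac{1+\alpha}{2\alpha}}.
\end{equation*}
This function satisfies
\begin{equation}
e^{-|s|}\leq\eta(s)\leq\min\big\{1,\ C_\varepsilon e^{-(1+\alpha)|s|/2}\big\},
\qquad\Big|\frac{\eta'}{\eta}\Big|\leq\frac{1+\alpha}{2},\qquad
\Big|\Big(\frac{\eta'}{\eta}\Big)'\Big|\leq\alpha.  \label{eta}
\end{equation}

\begin{corollary}\label{test}
The function $v=\eta(w)$ belongs to $H^1(M)$ and satisfies
\begin{align}
\int v^2|\nabla w|^3&\leq10\int v^2+C_\varepsilon R,  \label{t1}\\
\int|\nabla v|^2&\leq\Big(1+\frac\varepsilon2\Big)\int v^2+C_\varepsilon R,
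\label{t2}
\end{align}
where
\begin{equation*}
R=N+b+\int\Big(q^{3/2}+(S+6)_-^{3/2}\Big)v^2.
\end{equation*}
\end{corollary}

\begin{proof}
The function $v$ is bounded and $|\nabla v|\leq|\nabla w|\in L^2$, so $v\in H^1$.
Write $T=|\nabla w|$ and $W=4q+\frac12(S+6)_-$. By (\ref{eta}),
\begin{equation*}
\eta^2+\eta\eta''-2\eta'^2=\eta^2\big(1+(\eta'/\eta)'-(\eta'/\eta)^2\big)
\geq\big(\tfrac34-2\alpha\big)\eta^2.
\end{equation*}
So Lemma \ref{cubic} gives
\begin{equation*}
\big(\tfrac34-2\alpha\big)\int v^2T^3\leq\int(3+W)\,v^2\,T+C_\varepsilon(N+b).
\end{equation*}
Insert $3T\leq\frac14T^3+4$ and $WT\leq\alpha T^3+\alpha^{-1/2}W^{3/2}$. This
yields
\begin{equation*}
\int v^2T^3\leq\frac{8}{1-6\alpha}\int v^2+C_\varepsilon R,
\end{equation*}
which implies (\ref{t1}). Since $T^2\leq\frac13T^3+\frac43$, it also implies
\begin{equation*}
\int|\nabla v|^2\leq\frac{(1+\alpha)^2}{4}\int v^2T^2\leq
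\frac{(1+\alpha)^2}{1-6\alpha}\int v^2+C_\varepsilon R.
\end{equation*}
The last coefficient of $\int v^2$ is at most $1+11\alpha<1+\varepsilon/2$.
\end{proof}

\section{Choice of the potential\label{Pot}}

No curvature assumption is used in this section. Fix $0<\kappa<1$ and an integer
$N\geq9$, and put
\begin{equation*}
V=\Vol(M),\qquad D=\kappa^3V,\qquad\mu=dV/V.
\end{equation*}
Let $\mathcal{A}$ be the set of continuous functions $a:M\to[0,1]$ with
$\int a\,d\mu=\frac12$. Each of them satisfies
\begin{equation}
\mu\{a\geq\tfrac14\}\geq\tfrac13,\qquad\mu\{a>0\}\geq\tfrac12,\qquad
\mu\{a<1\}\geq\tfrac12.  \label{aa}
\end{equation}
Given a continuous $q>0$ and $a\in\mathcal{A}$, define $\varphi(z)>0$ by requiring
that the kernels
\begin{equation*}
\gamma(x,z)=\frac{a(x)\,G(x,z)}{\varphi(z)},\qquad\psi=\frac{\gamma}{1+\gamma}
\end{equation*}
satisfy
\begin{equation}
\int\psi(x,z)\,d\mu(x)=\frac1N\quad\text{for every }z\in M.  \label{col}
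\end{equation}
This determines $\varphi(z)$ uniquely, since the integral decreases strictly from
$\mu\{a>0\}$ to $0$ as $\varphi(z)$ runs through $(0,\infty)$.

\begin{lemma}\label{fix}
One can choose $q$ and $a$ so that $a>0$, $\varphi\in C^2(M)$, and the following
hold.\newline
(i) $q=\kappa^2+D^{2/3}\,\varphi^4/\|\varphi\|_{L^6}^4$.\newline
(ii) The function $\sigma=\varphi\,(-\Delta\varphi+q\varphi)$ is
nonnegative.\newline
(iii) If $\nu$ is the probability measure proportional to
$(\sigma+q\varphi^2)\,dV$, then
\begin{equation}
\int\psi(x,z)\,d\nu(z)\leq\frac2N\quad\text{for every }x\in M.  \label{row}
\end{equation}
\end{lemma}

\begin{proof}
We apply the Schauder fixed point theorem. In this proof, $A$ denotes constants
that may depend on $(M,g)$, $\kappa$ and $N$, but not on the pair $(q,a)$ under
consideration. They do not enter any later estimate. Let $\mathcal{Q}_0$ be the
set of continuous $q\geq\kappa^2$ with $\|q-\kappa^2\|_{L^{3/2}}\leq D^{2/3}$. For
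$q\in\mathcal{Q}_0$,
\begin{equation}
\int q\leq2\kappa^2V,\qquad\int q^{3/2}\leq3D.  \label{qq}
\end{equation}

We first show that
\begin{equation}
\sup\varphi\leq A,\qquad\|\varphi\|_{L^6}\geq1/A  \label{apriori}
\end{equation}
on $\mathcal{Q}_0\times\mathcal{A}$. The function $U(z)=\int G(z,\cdot)$ solves
$-\Delta U+qU=1$, and $U\leq\kappa^{-2}$. As $\psi\leq\gamma$, equation
(\ref{col}) gives $\varphi\leq NU/V$, which is the first bound. Next,
\begin{equation*}
V^2=\Big(\int qU\Big)^2\leq\int qU^2\int q\leq2\kappa^2V\int U.
\end{equation*}
So the set $Y=\{U\geq\frac14\kappa^{-2}\}$ has $\mu(Y)\geq\frac14$. Let $z\in Y$.
The function $G(z,\cdot)$ has $L^1$ norm at least $\frac14\kappa^{-2}$, and its
$L^2$ norm is at most $A$ because $G_q\leq G_{\kappa^2}$. Hence
$G(z,\cdot)\geq1/A$ on a set of volume at least $1/A$. By Lemma \ref{log} and
(\ref{qq}), the gradient of $\log G(z,\cdot)$ is bounded in $L^2$. The Poincar\'e
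inequality therefore shows that, for a larger $A$, we have $G(z,\cdot)\geq1/A$
outside a set of $\mu$-measure $\frac1{12}$. By (\ref{aa}),
$a\,G(z,\cdot)\geq1/(4A)$ on a set of $\mu$-measure at least $\frac14$. If
$\varphi(z)\leq1/(4A)$, the integral in (\ref{col}) would be at least
$\frac18>\frac1N$. So $\varphi>1/(4A)$ on $Y$, and (\ref{apriori}) follows.

Define
\begin{equation*}
q'=\kappa^2+D^{2/3}\,\varphi^4/\|\varphi\|_{L^6}^4.
\end{equation*}
By (\ref{apriori}), $q'\leq A_0$ for a constant $A_0$. From now on assume
$q\leq A_0$, so that (\ref{green}) holds uniformly. Together with (\ref{aa}) and
(\ref{col}), it gives $1/A\leq\varphi\leq A$ and
$\int\psi(1-\psi)\,d\mu(x)\geq1/A$ everywhere. By the implicit function theorem,
$\varphi$ is $C^1$ and
\begin{equation}
\nabla\log\varphi\,\int\psi(1-\psi)\,d\mu(x)
=\int\psi(1-\psi)\,\nabla_z\log G\,d\mu(x).  \label{grad}
\end{equation}
Thus $|\nabla\varphi|\leq A$, and $q'$ has Lipschitz constant at most some $A_1$.
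Let $\mathcal{Q}$ be the set of $q\in\mathcal{Q}_0$ with $q\leq A_0$ and Lipschitz
constant at most $A_1$. It is a nonempty compact convex subset of $C(M)$, and
$q'\in\mathcal{Q}$.

Let $q\in\mathcal{Q}$. For fixed $s>0$, the first two derivatives in $z$ of
$aG/(s+aG)$ are $O(d^{-1})$ and $O(d^{-2})$. Hence $\varphi\in C^2$, and we may
differentiate (\ref{col}) twice. Away from $x$, the function $\gamma(x,\cdot)$
solves $\mathrm{div}(\varphi^2\nabla\gamma)=\sigma\gamma$, so
\begin{equation*}
\mathrm{div}(\varphi^2\nabla\psi)=\sigma\,\psi(1-\psi)
-\frac{2\varphi^2|\nabla\gamma|^2}{(1+\gamma)^3}.
\end{equation*}
Integrating in $x$ and using (\ref{col}), we find
\begin{equation}
\sigma\int\psi(1-\psi)\,d\mu(x)=
2\varphi^2\int\frac{|\nabla_z\gamma|^2}{(1+\gamma)^3}\,d\mu(x).  \label{sigma}
\end{equation}
Therefore $0\leq\sigma\leq A$, and $\nu$ has density at most $A$.

We now define a new weight $a'$. For $0\leq s\leq1$ let
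\begin{equation*}
r(x,s)=\int\frac{s\,G(x,z)}{\varphi(z)+s\,G(x,z)}\,d\nu(z).
\end{equation*}
Then $r(x,0)=0$, $1/A\leq\partial_sr\leq A$ and $|\nabla_xr|\leq A$. For
$\rho\geq0$ put
\begin{equation*}
a_\rho(x)=\max\{s\in[0,1]:r(x,s)\leq\rho\}.
\end{equation*}
This is Lipschitz in $(x,\rho)$ with constant $A$. Its mean is $0$ for $\rho=0$
and $1$ for $\rho=1$, and it increases strictly as long as it is less than $1$.
So there is a unique $\rho>0$ with $a_\rho\in\mathcal{A}$. We set $a'=a_\rho$ and
note that $a'>0$.

The map $(q,a)\mapsto(q',a')$ sends the closed convex set
$\mathcal{Q}\times\mathcal{A}\subset C(M)^2$ into a compact subset of itself. It
is continuous. Indeed, if $(q,a)$ converges uniformly, then $\varphi$,
$\nabla\varphi$ and $\sigma$ converge pointwise and boundedly by (\ref{col}),
(\ref{grad}) and (\ref{sigma}). By equicontinuity, $q'$ and $r$ converge
uniformly. So does $a'$, by the lower bound for $\partial_sr$ and the uniqueness
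of $\rho$. Hence the map has a fixed point, and (i) and (ii) hold there.

At the fixed point, $\int\psi(x,z)\,d\nu(z)=r(x,a(x))\leq\rho$, with equality
wherever $a<1$. The $\mu$-average of the left side is $1/N$ by (\ref{col}). So
(\ref{aa}) gives $\rho\leq2/N$, which is (iii).
\end{proof}

We fix $q$ and $a$ as in the lemma. Note that $q\in C^2$ and that (\ref{qq})
holds. Put
\begin{equation*}
m=\int\sigma=\int\big(|\nabla\varphi|^2+q\varphi^2\big).
\end{equation*}
The total mass of $(\sigma+q\varphi^2)\,dV$ is at most $2m$. With
$\Lambda=D^{2/3}\|\varphi\|_{L^6}^{-4}$ we have $q\geq\Lambda\varphi^4$. Hence
$m\geq D^{2/3}\|\varphi\|_{L^6}^2$, that is, $\Lambda m^2\geq D^2$. So every
measurable set $B$ satisfies
\begin{equation}
\int_B\sigma\leq2m\,\nu(B),\qquad\int_B\varphi^6\leq\frac{2m^3}{D^2}\,\nu(B).
\label{mass}
\end{equation}

Let $k\geq1$, let $e_0,\dots,e_{k-1}$ be orthonormal eigenfunctions for
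$\lambda_0,\dots,\lambda_{k-1}$, and let $P$ be the orthogonal projection onto
their span. Then
\begin{equation}
\lambda_k\Big(\int v^2-\int(Pv)^2\Big)\leq\int|\nabla v|^2
\quad\text{for all }v\in H^1(M).  \label{gap}
\end{equation}
If $p_j\geq0$ are functions with $\sum_jp_j\leq1$ and $\int p_j\,d\mu\leq\ell$ for
each $j$, the Cauchy--Schwarz inequality gives
\begin{equation}
\sum_{l<k}\sum_j\Big(\int p_j|e_l|\Big)^2\leq
\ell V\sum_{l<k}\sum_j\int p_j\,e_l^2\leq k\,\ell\,V.  \label{low}
\end{equation}

The next lemma says that, if there are few low eigenvalues, then the integral in
(\ref{col}) comes mostly from small values of $\psi$. Define
\begin{equation*}
\omega(z)=N\int\psi^2(x,z)\,d\mu(x).
\end{equation*}

\begin{lemma}\label{small}
If $\lambda_k\geq1$ for some $1\leq k\leq\kappa^4N$, then
$\int\omega\,d\nu\leq2^{10}\kappa^2$.
\end{lemma}

\begin{proof}
We use the symmetry of $G$ to regard $z$ as the pole. Choose $z_1,\dots,z_N$
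independently with law $\nu$, and define
\begin{equation*}
p_j(x)=\frac{\gamma(x,z_j)}{\sum_l\gamma(x,z_l)},\qquad
\pi_j(x)=\psi(x,z_j)\prod_{l\neq j}\big(1-\psi(x,z_l)\big).
\end{equation*}
Since $\pi_j=\gamma(x,z_j)/\prod_l(1+\gamma(x,z_l))$, we have $\pi_j\leq p_j$. By
independence, Jensen's inequality and (\ref{row}),
\begin{equation*}
\EE\,\pi_j^2(x)\geq\Big(1-\frac2N\Big)^{2N-2}\int\psi^2(x,z)\,d\nu(z)
\geq2^{-8}\int\psi^2(x,z)\,d\nu(z).
\end{equation*}
It follows that
\begin{equation*}
2^{-8}\int\omega\,d\nu\leq\EE\sum_j\int\pi_j^2\,d\mu.
\end{equation*}
We show that the last sum is at most $4\kappa^2$ for every choice of the points.

Let $J$ be the set of indices with $\int p_j\,d\mu\leq1/(\kappa^2N)$. As
$\sum_jp_j=1$, at most $\kappa^2N$ indices lie outside $J$. By (\ref{col}),
$\int\pi_j^2\,d\mu\leq1/N$ for every $j$, so these indices contribute at most
$\kappa^2$. The factor $a(x)$ cancels in $p_j$, and hence Lemma \ref{log} applies
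to the $p_j$. Together with (\ref{gap}), (\ref{low}) and (\ref{qq}), it gives
\begin{equation*}
\sum_{j\in J}\int p_j^2\leq\sum_{j\in J}\int(Pp_j)^2+\sum_j\int|\nabla p_j|^2
\leq\frac{kV}{\kappa^2N}+2\kappa^2V\leq3\kappa^2V.
\end{equation*}
So the indices in $J$ contribute at most $3\kappa^2$.
\end{proof}

\section{Spectral estimate\label{Est}}

We can now prove Theorem \ref{A1}. Its inequality is invariant under scaling, so
we may take $K=1$. Since $k=\cN(1+\varepsilon)$ satisfies $k\geq1$ and
$\lambda_k>1+\varepsilon$, it suffices to establish the following form.

\begin{theorem}\label{main}
Let $(M,g)$ be a closed connected three-dimensional manifold of volume $V$, and
let $0<\varepsilon\leq1$ and $k\geq1$. If
\begin{equation*}
k+b+\int(S+6)_-^{3/2}\leq\exp(-C_0/\varepsilon^2)\,V,
\end{equation*}
where $C_0$ is a universal constant, then $\lambda_k\leq1+\varepsilon$.
\end{theorem}

\begin{proof}
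Let $\kappa=\exp(-C_1/\varepsilon)$, where the large universal constant $C_1$ is
fixed at the end. The constants $C$, $c$ and $C_\varepsilon$ below do not depend
on $C_1$. Put
\begin{equation*}
t=\kappa^{3/\alpha},\qquad D=\kappa^3V,\qquad N=\lfloor tD\rfloor.
\end{equation*}
We take $C_0$ so large that $\exp(-C_0/\varepsilon^2)\leq t^7\kappa^3/20$. The
hypothesis then gives $tD\geq20$, and
\begin{equation}
N\geq9,\qquad k\leq t^6N\leq\kappa^4N,\qquad N+b\leq2tD,\qquad
\int(S+6)_-^{3/2}\leq D.  \label{param}
\end{equation}
Suppose, to the contrary, that $\lambda_k>1+\varepsilon$. We use the objects
constructed in Section \ref{Pot} for these values of $\kappa$ and $N$. By Lemma
\ref{small},
\begin{equation}
\int\omega\,d\nu\leq C\kappa^2.  \label{om}
\end{equation}

Choose points $x_1,\dots,x_N$ with law $\mu$, and random variables
$\xi_1,\dots,\xi_N\in\{0,1\}$ with mean $t$, all independent. Almost surely the
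points are distinct. Write
\begin{equation*}
\gamma_i=\gamma(x_i,\cdot),\qquad\psi_i=\psi(x_i,\cdot),\qquad
p_i=\gamma_i\Big/\sum_j\gamma_j.
\end{equation*}
Let $L=4000$, and let $J$ be the set of indices with $\int p_i\,d\mu\leq L/N$. It
depends only on the points, and at most $N/L$ indices lie outside it. Define
\begin{equation*}
I=\{i\in J:\xi_i=1\},\qquad f=\sum_{i\in I}a(x_i)G(x_i,\cdot),\qquad
h=\sum_{i\notin I}a(x_i)G(x_i,\cdot).
\end{equation*}
Finally, put
\begin{equation*}
\theta=\frac{f}{f+h}=\sum_{i\in J}\xi_i\,p_i,\qquad w=\log\frac fh,\qquad
v=\eta(w).
\end{equation*}
If $I$ is empty or contains all indices, then $\theta$ is constant. In that case
we set $w=-\infty$ or $w=+\infty$, respectively, and we take $v$ and $\nabla w$ to
be zero. Corollary \ref{test} then applies in all cases.

Denote by $\EE_\xi$ the expectation over the $\xi_i$ with the points fixed. Then
$\EE_\xi\theta\leq t$ pointwise. By (\ref{eta}),
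\begin{equation}
v\leq C_\varepsilon\,\theta^{(1+\alpha)/2}.  \label{vtheta}
\end{equation}
In particular $\EE\,v^2\leq C_\varepsilon t$ pointwise. So by (\ref{qq}) and
(\ref{param}), the error term of Corollary \ref{test} satisfies
\begin{equation}
\EE\,R\leq C_\varepsilon\,t\,\kappa^3V.  \label{err}
\end{equation}

Our first claim is a lower bound that exceeds (\ref{err}) by a factor of order
$1/\kappa$.
\begin{equation*}
\text{\textbf{Claim 1:}}\qquad\EE\int v^2|\nabla w|^3\geq c\,t\,\kappa^2V.
\end{equation*}

Let $\zeta$ be the function of $w$ that equals $0$ for $w\leq\log4$, equals $1$
for $w\geq\log8$, and is linear in between. It is Lipschitz on $M$. It equals $1$
where $\theta\geq\frac89$, and it vanishes outside $B=\{\theta>\frac45\}$. By
(\ref{eta}), $|\nabla\zeta|^3\leq Cv^2|\nabla w|^3$. So it is enough to bound
$\EE\int|\nabla\zeta|^3$ from below. We do this by estimating $\EE\,Q(\zeta)$ from
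both sides, where
\begin{equation*}
Q(u_1,u_2)=\int\big(\varphi^2\langle\nabla u_1,\nabla u_2\rangle
+\sigma u_1u_2\big),\qquad Q(u)=Q(u,u).
\end{equation*}
This form is nonnegative by Lemma \ref{fix}(ii).

For the lower bound, let $U_i=\min\{\gamma_i,56\}$. It is Lipschitz, and
$\psi_i\leq U_i\leq57\psi_i$. The function $\varphi U_i$ is the minimum of two
supersolutions of $-\Delta+q$, and it is a solution where $\gamma_i<56$. Hence
\begin{equation*}
\tau_i=\varphi\,(-\Delta+q)(\varphi U_i)
=-\mathrm{div}(\varphi^2\nabla U_i)+\sigma U_i
\end{equation*}
is a nonnegative measure supported in $\{\gamma_i\geq56\}$. It depends only on
$x_i$, and $Q(U_i,u)=\int u\,d\tau_i$ for Lipschitz $u$. In particular
$\tau_i(M)=\int\sigma U_i$. By (\ref{col}), (\ref{row}) and the definition of
$\nu$,
\begin{equation}
\EE\,U_i\leq\frac{57}{N},\qquad\frac mN\leq\EE\,\tau_i(M)\leq\frac{57m}{N},
\qquad\tau_i(M)\leq\frac{228\,m}{N}.  \label{tau}
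\end{equation}

Let $\Omega_i=\{\sum_{j\neq i}\gamma_j\leq7\}$. At each point $z$,
\begin{equation*}
\EE\Big(1+\sum_{j\neq i}\gamma_j(z)\Big)^{-1}\geq
\prod_{j\neq i}\EE\big(1-\psi_j(z)\big)=\Big(1-\frac1N\Big)^{N-1}\geq\frac14.
\end{equation*}
So $z\in\Omega_i$ with probability at least $\frac17$. Since $\Omega_i$ is
independent of $\tau_i$, we get $\EE\,\tau_i(\Omega_i)\geq m/(7N)$. Discarding the
indices outside $J$ and using (\ref{tau}), we obtain
\begin{equation*}
\EE\sum_{i\in I}\tau_i(\Omega_i)=t\,\EE\sum_{i\in J}\tau_i(\Omega_i)
\geq t\Big(\frac17-\frac{228}{L}\Big)m\geq\frac{tm}{14}.
\end{equation*}
If $i\in I$, then on $\Omega_i\cap\{\gamma_i\geq56\}$ we have
$\theta\geq p_i\geq\frac89$ and therefore $\zeta=1$. So $U=\sum_{i\in I}U_i$
satisfies
\begin{equation*}
\EE\,Q(U,\zeta)=\EE\sum_{i\in I}\int\zeta\,d\tau_i\geq\frac{tm}{14}.
\end{equation*}
On the other hand, treating the terms $i=j$ and $i\neq j$ separately and using
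independence and (\ref{tau}),
\begin{equation*}
\EE\,Q(U)\leq\EE\sum_{i,j}\xi_i\xi_j\int U_j\,d\tau_i
\leq56\cdot57\,tm+57^2\,t^2m\leq Ctm.
\end{equation*}
The Cauchy--Schwarz inequality now gives
\begin{equation}
\EE\,Q(\zeta)\geq c\,t\,m.  \label{Qlow}
\end{equation}

For the upper bound we estimate the size of $B$. Fix $z$. With the points fixed,
$\theta(z)$ has mean at most $t\leq\frac14$ and variance at most
$t\sum_ip_i^2(z)$. By Chebyshev's inequality, $z\in B$ with conditional
probability at most $4t\sum_ip_i^2(z)$. The sum $\sum_i\psi_i(z)$ has mean $1$ and
variance at most $\omega(z)$. It is therefore less than $\frac12$ with probability
at most $4\omega(z)$. When it is at least $\frac12$, we have
$p_i\leq\min\{1,2\gamma_i\}\leq3\psi_i$ at $z$. As $\sum_ip_i^2\leq1$ in all
cases, $\EE\sum_ip_i^2(z)\leq13\,\omega(z)$. By (\ref{om}),
\begin{equation*}
\EE\,\nu(B)\leq52\,t\int\omega\,d\nu\leq C\,t\kappa^2.
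\end{equation*}
H\"older's inequality and (\ref{mass}) show that
\begin{align*}
Q(\zeta)&\leq\Big(\int|\nabla\zeta|^3\Big)^{2/3}\Big(\int_B\varphi^6\Big)^{1/3}
+\int_B\sigma\\
&\leq m\Big(\frac1D\int|\nabla\zeta|^3\Big)^{2/3}\big(2\nu(B)\big)^{1/3}
+2m\,\nu(B).
\end{align*}
Take expectations, apply H\"older's inequality once more, and compare with
(\ref{Qlow}). The result is
\begin{equation*}
c\,t\leq C\Big(\frac1D\,\EE\int|\nabla\zeta|^3\Big)^{2/3}(t\kappa^2)^{1/3}
+C\,t\kappa^2.
\end{equation*}
For large $C_1$ the last term is absorbed by the left side. Hence
\begin{equation*}
\EE\int|\nabla\zeta|^3\geq c\,tD/\kappa=c\,t\kappa^2V,
\end{equation*}
and \textbf{Claim 1} is proved.

The second claim controls the component of $v$ along the low eigenfunctions.
\begin{equation*}
\text{\textbf{Claim 2:}}\qquad\EE\int(Pv)^2\leq C_\varepsilon\,t\,\kappa^3V.
\end{equation*}

Fix the points $x_i$. Put $\delta=t^{(1+\alpha)/2}$ and
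$\hat v=\max\{v-\delta,0\}$. We have $d\theta/dw=\theta(1-\theta)\geq\frac14e^{-|w|}$.
By (\ref{eta}), $|\eta'|\leq1$, and
$e^{|w|}\leq C_\varepsilon\delta^{-2}\leq C_\varepsilon t^{-2}$ wherever
$v\geq\delta$. So $\hat v$ is a Lipschitz function of $\theta\in[0,1]$ with
constant $C_\varepsilon t^{-2}$. Changing one variable $\xi_i$ with $i\in J$
therefore changes $\int\hat v\,e_l$ by at most $C_\varepsilon t^{-2}\int p_i|e_l|$.
The variables with $i\notin J$ have no effect.

If a function of independent random variables changes by at most $c_i$ when the
$i$-th variable changes, then its variance is at most $\sum_ic_i^2$. This follows
from the Efron--Stein inequality, see \cite[Chapter 3]{BLM}. Combining it with
(\ref{low}) and (\ref{param}), we get
\begin{equation*}
\EE_\xi\int\big(P(\hat v-\EE_\xi\hat v)\big)^2\leq
C_\varepsilon\,t^{-4}\,\frac{kLV}{N}\leq C_\varepsilon\,t^2V.
\end{equation*}
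By (\ref{vtheta}) and Jensen's inequality,
$0\leq\EE_\xi\hat v\leq C_\varepsilon\delta$ pointwise. Also
$0\leq v-\hat v\leq\delta$. Since $P$ has norm one, we conclude that
\begin{equation*}
\EE_\xi\int(Pv)^2\leq C_\varepsilon(t^2+\delta^2)V\leq C_\varepsilon\,t^{1+\alpha}V.
\end{equation*}
As $t^\alpha=\kappa^3$, this gives \textbf{Claim 2}.

We now combine the two claims. From (\ref{gap}), (\ref{t2}) and
$\lambda_k>1+\varepsilon$ we get
\begin{equation*}
\frac\varepsilon2\int v^2\leq2\int(Pv)^2+C_\varepsilon R.
\end{equation*}
By \textbf{Claim 2} and (\ref{err}), $\EE\int v^2\leq C_\varepsilon t\kappa^3V$.
Then \textbf{Claim 1}, (\ref{t1}) and (\ref{err}) yield
\begin{equation*}
c\,t\kappa^2V\leq\EE\int v^2|\nabla w|^3\leq C_\varepsilon\,t\kappa^3V.
\end{equation*}
Thus $\kappa\geq c\exp(-C/\varepsilon)$. This is false if $C_1$ is a sufficiently
large universal constant, and the contradiction proves the theorem.
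\end{proof}

\begin{proof}[Proof of Corollary \ref{A2}]
Let
\begin{equation*}
K'=\max\left\{K,\ \Big(\frac{k+b}{c(\varepsilon)\Vol(M)}\Big)^{2/3}\right\}.
\end{equation*}
Then $K'>0$ and $S\geq-6K'$, so Theorem \ref{A1} gives
$\cN((1+\varepsilon)K')>k$. Hence $\lambda_k\leq(1+\varepsilon)K'$, which implies
the stated bound. For the last assertion let $i\to\infty$ and then
$\varepsilon\to0$.
\end{proof}

\section{Universal covers\label{Cov}}

In this section we deduce Theorem \ref{A3}. Besides (\ref{tower}), two known
facts are needed. The fundamental group of a closed three-manifold is residually
finite, by the work of Hempel \cite{He} and geometrization. So there is a tower
$M_i$ over $M$. By L\"uck's theorem \cite{Lu}, $b_1(M_i)/d_i\to b_1^{(2)}(M)$
along any such tower.

\begin{proof}[Proof of Theorem \ref{A3}]
The first inequality is trivial for $K=0$, so let $K>0$. Let
$\lambda>(1+\varepsilon)K$ be a continuity point of $\widetilde{\cN}$. Theorem
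\ref{A1}, applied to $M_i$, gives
\begin{equation*}
d_i^{-1}\cN_{M_i}(\lambda)\geq c(\varepsilon)K^{3/2}\Vol(M)-d_i^{-1}b(M_i).
\end{equation*}
We have $b(M_i)\leq b_1(M_i)$, and $b(M_i)=0$ if $M$ is aspherical. Let
$i\to\infty$, and then let $\lambda$ decrease to $(1+\varepsilon)K$. Since
$\widetilde{\cN}$ is right continuous, the first inequality follows.

Now let $K\geq0$, and take any $K'>K$ with
$c(\varepsilon)K'^{3/2}\Vol(M)>b_1^{(2)}(M)$. In the aspherical case take any
$K'>K$. By the first inequality, $\widetilde{\cN}((1+\varepsilon)K')>0$. Hence
$\lambda_0(\widetilde M)\leq(1+\varepsilon)K'$. Taking the infimum over such $K'$
gives the second inequality.
\end{proof}

\end{document}
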